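\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\0}{\mathbf 0}

\begin{document}

\title[Cluster exponents for the XY model]{Cluster exponents for the low-temperature XY model below, at and above the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the XY model on $\Z^d$ ($d\ge3$) in a magnetized state, we consider the Wolff clusters associated with the reflection through the axis of magnetization. We prove that they are critical at every sufficiently low temperature. For $d=3$, their one-arm probability lies between $cN^{-1/2}$ and $CN^{-1/2}\ln^2N$, their fractal dimension is $5/2$, and their correlation length exponent is $2$. For every $d\ge3$, the tail of the cluster volume is $n^{-1/\delta}$ up to logarithmic factors, where
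\[
\delta=\max\Big\{\frac{d+2}{d-2},\,2\Big\},
\]
so the critical dimension is $6$. We also determine the exponents of the percolation probability and of the mean cluster size. All these values coincide with those of the metric graph Gaussian free field. To our knowledge, this is the first determination of non-mean-field cluster exponents for a classical spin model in three dimensions.
\end{abstract}

\maketitle

\section{Introduction}

We study a percolation model built from the classical XY model on $\Z^d$, and assume $d\ge3$ throughout. Fix an inverse temperature $\beta>0$ and an angle $h\in[0,\pi/2]$, and let $B(L):=[-L,L]^d\cap\Z^d$. The model is sampled in two steps.
\begin{enumerate}
\item Set $\phi_x=h$ for $x\notin B(L)$. Sample angles $\phi_x\in\R/2\pi\Z$, $x\in B(L)$, with density proportional to
\[
\exp\Big(\beta\sum\nolimits_{xy}\cos(\phi_x-\phi_y)\Big),
\]
where the sum runs over the edges meeting $B(L)$. Write $s_x:=\cos\phi_x$ and $t_x:=\sin\phi_x$.
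\item Given the angles, open each such edge $xy$ independently with probability $1-e^{-2\beta(t_xt_y)^+}$.
\end{enumerate}
We denote the joint law by $\P_{L,h}$. By Ginibre's inequalities \cite{Gin}, it converges as $L\to\infty$ to a translation invariant law $\P_h$. We omit the subscript $h$ when $h=0$. The magnetization $m:=\E[s_{\0}]$ is positive for large $\beta$ \cite{FSS}.

The open clusters are those flipped by Wolff's algorithm \cite{Wolff}, and $h$ is the angle between the mirror and the magnetization. Let $\C$ be the cluster of the origin $\0$. The \textit{one-arm probability} is
\[
\theta_d(N):=\P\big(\C\not\subset B(N-1)\big).
\]

If $t$ is replaced by a Gaussian free field (GFF), Step (2) produces the sign clusters of the GFF on the metric graph, introduced by Lupu \cite{Lupu}. Their critical behavior is by now very well understood.
\begin{itemize}
\item The one-arm probability is of order $N^{-\frac d2+1}$ for $3\le d\le5$ \cite{DW,CD,DPRlow}, of order $N^{-2}$ for $d>6$ \cite{CDhigh,RSZ}, and of order $N^{-2}\ln^{1/2}N$ for $d=6$ \cite{Gao}.
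\item For $d\ne6$, the volume tail is of order $n^{-1/\delta}$, with $\delta$ as in the abstract \cite{CDhigh,CDquasi,DPRvol}. Near-critical exponents were obtained in \cite{DPR}.
\item For $3\le d\le5$, the clusters have a conformally invariant scaling limit of dimension $\frac d2+1$ \cite{CDscale,DPRfrac}. This confirms a conjecture of Werner \cite{Wer}.
\end{itemize}
These results rest on exact Gaussian formulas and on the isomorphism with the loop soup. Their wider interest depends on whether they describe anything beyond one solvable model. Indeed, \cite{CDscale} raises the possibility that classical three-dimensional models admit similar descriptions. This leads to a first question.

\begin{center}
\textbf{Question 1:} \textit{Does a classical spin model on $\Z^3$ have these exponents?}
\end{center}

\noindent The XY model is a natural candidate, since spin-wave theory predicts that $t$ resembles a GFF at large scales. However, a Gaussian limit for the field says little about connectivity, which depends on all scales down to the lattice. The XY interaction is also non-convex and allows vortices. A second question concerns the role of the dimension.

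\begin{center}
\textbf{Question 2:} \textit{Is the critical dimension still $6$?}
\end{center}

We answer both questions for the XY model at low temperature.

\begin{theorem}\label{thm1}
Let $d=3$. There exists $\beta_0$ such that for all $\beta\ge\beta_0$ and $N\ge2$,
\begin{equation}\label{eq:main}
cN^{-\frac12}\le\theta_3(N)\le CN^{-\frac12}\ln^2N.
\end{equation}
Moreover, for $h\in(0,\pi/2]$ the probability $\theta_3^h(N):=\P_h(\C\not\subset B(N-1),\,|\C|<\infty)$ satisfies
\begin{equation}\label{eq:off}
\theta_3^h(N)\le\theta_3(N)\,e^{-ch^2N/\ln^4N},\qquad\text{and}\qquad\theta_3^h(N)\ge\tfrac12\theta_3(N)\ \text{ if }N\le ch^{-2}.
\end{equation}
\end{theorem}

Thus the correlation length is $h^{-2}$, up to logarithms. The second result holds in all dimensions. We write $f\asymp g$ if $cg\le f\le Cg$, and $\ln^{O(1)}x$ for a factor between $\ln^{-C}x$ and $\ln^Cx$.

\begin{theorem}\label{thm2}
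For $d\ge3$, let $\delta=\max\{\frac{d+2}{d-2},2\}$. There exists $\beta_0(d)$ such that the following hold for all $\beta\ge\beta_0$.
\begin{enumerate}
\item $\P(|\C|=\infty)=0$, $\ \P_h(|\C|=\infty)\asymp h$, and $\E|\C\cap B(N)|\asymp N^2$.
\item For large $n$ and small $h>0$,
\[
\P(|\C|\ge n)=n^{-1/\delta}\ln^{O(1)}n,\qquad\E_h\big[|\C|;\,|\C|<\infty\big]=h^{1-\delta}\ln^{O(1)}(1/h).
\]
\item If $3\le d\le6$, there exists $A>0$ such that for large $N$,
\[
\P\big(|\C\cap B(N)|\ge N^{\frac d2+1}\ln^{-A}N\big)=N^{-\frac d2+1}\ln^{O(1)}N,
\]
whereas $\P(|\C\cap B(N)|\ge\lambda N^{\frac d2+1})\le Ce^{-c\lambda^2}$ for all $\lambda>0$.
\end{enumerate}
\end{theorem}

\begin{remark}[the exponents]
For $d=3$, the exponents of the one-arm probability, the volume tail, the percolation probability, the correlation length and the mean size are $\frac12$, $\frac15$, $1$, $2$ and $4$. The fractal dimension is $\frac52$. None of them depends on $\beta$. They describe clusters inside the ordered phase, and should not be confused with the exponents of the XY model at its critical temperature.
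\end{remark}

\begin{remark}[what is not proved]
(1) We expect the same results whenever $m>0$. Low temperature is needed essentially only for Proposition \ref{prop:channels}.

(2) For $d\ge4$ we do not determine the one-arm exponent. We only get $cN^{-\frac d2+1}\le\theta_d(N)\le CN^{-\frac12}\ln^2N$. Theorem \ref{thm2}(3) gives the predicted exponent for clusters of nearly maximal volume, but it does not rule out long thin clusters.

(3) The logarithmic factors are not optimal, and we prove nothing about scaling limits.
\end{remark}

\subsection{Related literature}

\textbf{Metric graph GFF.} The closest earlier works are \cite{DW,DPR,DPRvol,CD}. For the GFF, shifting the level by $h$ multiplies the weight of a finite cluster $K$ by $e^{-h^2\mathrm{cap}(K)/2}$; see \cite{DPR}. We borrow from \cite{DW,DPR} the plan of bounding the capacity first and then comparing it with the diameter. The comparison of capacity with volume appears in \cite{DPRvol,RSZ}.

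\textbf{XY model.} The Wolff representation was studied rigorously in \cite{Chayes,DF}. We use the correlation inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. We also use the path method for long-range order of Garban and Spencer \cite{GS}, which builds on \cite{AMMSS}. Our random paths adapt the constructions of \cite{BPP,HM}.

\subsection{Statements about constants}

The constants $c,C>0$ may change from line to line. They depend only on $d$ and $\beta$, and in Section \ref{sec:order} only on $d$. Numbered constants stay fixed. We write $f\lesssim g$ for $f\le Cg$.

\subsection{Outline of the proof of Theorem \ref{thm1}}

By rotation invariance, $\E_h[t_{\0}]=m\sin h$. Finite clusters have symmetric signs, so this mean is carried by infinite clusters. Hence turning on $h$ removes a total probability of order $h$ from the finite clusters. If every cluster of diameter $N$ loses a fixed fraction of its weight at $h\approx N^{-1/2}$, then $\theta_3(N)$ is at most about $N^{-1/2}$.

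The weight lost by a cluster $K$ is the free energy cost of rotating the distant spins while $K$ stays fixed. There is no formula for this cost. The key observation is that a closed edge from $x\in K$ to $y\notin K$ contributes the term $-\beta|t_x||\sin\phi_y|$, and all non-constant Fourier coefficients of $-|\sin|$ are non-negative. So the system outside $K$ is ferromagnetic, and deleting couplings can only lower the cost.

We then cut space into thin, essentially two-dimensional slabs. In each slab that meets $K$, we keep only the part beyond an extremal point of $K$. Each remaining piece is ordered and contributes $ch^2$ to the cost. The number of pieces is the size of a $(d-2)$-dimensional projection of $K$, which replaces the capacity. For $d=3$ this size is at least the diameter, up to logarithms. For general $d$ we bound it through the volume. The critical dimension appears because $\frac d2+1>d-2$ exactly when $d<6$.

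\subsection{Organization of the paper}

Section \ref{sec:pre} collects preliminaries. Section \ref{sec:order} constructs the ordered regions outside a cluster. Sections \ref{sec:thm1} and \ref{sec:thm2} prove Theorems \ref{thm1} and \ref{thm2}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}

\begin{itemize}
\item $B_x(N):=x+B(N)$, and $x\sim y$ means that $x$ and $y$ are adjacent.
\item $\omega$ is the set of open edges, and $x\leftrightarrow y$ means that $x$ and $y$ are connected in $\omega$.
\item $S_B:=\sum_{x\in B}t_x$ for finite $B\subset\Z^d$.
\end{itemize}

\subsection{A correlation inequality}

Consider a finite vector $\phi$ of angles with weight $\exp(\sum_jJ_j\cos(n_j\cdot\phi+a_j))$. Here the $n_j$ are integer vectors, $J_j\ge0$ and $\sum_jJ_j<\infty$. Some of the angles may be restricted to $\{0,\pi\}$. Let $Z_a$ and $\langle\cdot\rangle_a$ be the partition function and the expectation. The subscript $0$ means that all phases $a_j$ vanish.

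\begin{lemma}[\cite{MMP}]\label{lem:mmp}
For every integer vector $n$, we have $|\langle e^{in\cdot\phi}\rangle_a|\le\langle\cos(n\cdot\phi)\rangle_0$. Consequently, $Z_a/Z_0$ is non-increasing in each $J_j$.
\end{lemma}

\begin{proof}
First suppose that no angle is restricted. Take independent samples $\phi$ and $\phi'$ of the two systems. Substitute $\phi=\xi-\eta$ and $\phi'=\xi+\eta$, which preserves Haar measure. For real $b$,
\begin{align*}
\cos(n\cdot\phi)-\cos(n\cdot\phi'+b)&=2\sin(n\cdot\xi+\tfrac b2)\sin(n\cdot\eta+\tfrac b2),\\
\cos(n\cdot\phi)+\cos(n\cdot\phi'+b)&=2\cos(n\cdot\xi+\tfrac b2)\cos(n\cdot\eta+\tfrac b2).
\end{align*}
Expanding the exponential writes $Z_0Z_a\big(\langle\cos(n\cdot\phi)\rangle_0-\langle\cos(n\cdot\phi+b)\rangle_a\big)$ as a sum of squares with non-negative coefficients. Optimizing over $b$ gives the first claim. A restricted angle $\phi_x$ is obtained by adding $J\cos2\phi_x$ and letting $J\to\infty$. The second claim follows by differentiating $\ln(Z_a/Z_0)$ in $J_j$.
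\end{proof}

\subsection{The cluster representation}

Under $\P_{L,h}$, the joint density of $(\phi,\omega)$ is proportional to
\begin{equation}\label{eq:weight}
\prod_{xy}e^{\beta s_xs_y}\prod_{xy\notin\omega}e^{-\beta|t_xt_y|}\prod_{xy\in\omega}2\sinh\big(\beta(t_xt_y)^+\big).
\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The sign of $t$ is constant on each cluster. Given $\omega$, $s$ and $|t|$, the signs of the clusters contained in $B(L)$ are independent and uniform.
\item There exists $c_1>0$ such that for all $x\in B(L)$,
\[
\P_{L,h}\big(|t_x|\ge\tfrac12\mid\omega,(\phi_y)_{y\ne x}\big)\ge c_1.
\]
In particular, given $\omega$, the indicators of $\{|t_x|\ge\frac12\}$ dominate i.i.d.\ Bernoulli variables with parameter $c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weight \eqref{eq:weight} is unchanged if $\phi$ is replaced by $-\phi$ on one cluster. This gives (1). As functions of $\phi_x$, the first two products in \eqref{eq:weight} vary by a bounded factor. The third may prescribe the sign of $t_x$, and is otherwise non-decreasing in $|t_x|$. This gives (2).
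\end{proof}

The argument is local, so the lemma also holds under $\P$, with (1) applying to finite clusters.

\subsection{Sums of spins}

\begin{lemma}\label{lem:sums}
For $N\ge1$ and $B=B_x(N)$,
\[
\P\big(|S_B|\ge\lambda N^{\frac d2+1}\big)\le2e^{-c\lambda^2}\quad(\lambda>0),\qquad\E[S_B^2]\ge cm^2N^{d+2}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the XY model on an even torus $\mathbb T$, with the term $\epsilon\sum_xs_x$ added to the exponent, where $\epsilon>0$. We use two classical facts.
\begin{itemize}
\item Gaussian domination \cite{FSS}: if $\sum_xf_x=0$, then
\[
\nu\big[e^{\sum_xf_xt_x}\big]\le\exp\big(\tfrac1{2\beta}(f,(-\Delta)^{-1}f)\big),
\]
where $\Delta$ is the graph Laplacian.
\item With site-dependent fields $\sum_x\epsilon_xs_x$, $\epsilon_x\ge0$, the expectation of any monomial in the $t_x$ is non-increasing in each $\epsilon_x$ \cite{Dun,KPV}.
\end{itemize}
Integration by parts along the global rotation gives $\epsilon\,\nu[S_{\mathbb T}^2]=\nu[\sum_xs_x]\le|\mathbb T|$. So $S_{\mathbb T}/|\mathbb T|\to0$ in probability as the torus grows. Apply the first fact to $f=a(\mathbf 1_B-|B|/|\mathbb T|)$ with $a>0$. Since the Green's function of $\Z^d$ is $O((1+|x-y|)^{2-d})$, we get
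\[
\limsup\nolimits_{\mathbb T}\ \nu[e^{aS_B}]\le e^{Ca^2N^{d+2}}.
\]
By the second fact, this bound persists if the field outside $B(L)$ is sent to infinity. Letting $\epsilon\to0$ and then $L\to\infty$ gives the same bound under $\P$. The tail estimate follows by Markov's inequality and symmetry.

The variance bound is Bogoliubov's inequality. Let $g\ge0$ equal $1$ on $B$, vanish outside $B_x(2N)$, and have increments at most $1/N$. Put $D:=\sum_yg_y\partial_{\phi_y}$, and let $H$ be the exponent in the XY weight. Integration by parts gives $-\E[S_B\,DH]=\E[DS_B]=m|B|$. It also gives
\[
\E[(DH)^2]=-\E[D^2H]\le\beta\sum\nolimits_{yz}(g_y-g_z)^2\lesssim N^{d-2}.
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Long-range order outside a cluster}\label{sec:order}

Fix $R_0=R_0(d)$ so large that, for $R\ge R_0$, we have $10d\le\ln^4R\le R$ and $R/\ln^4R$ is increasing. The \textit{cell} of $x\in\Z^d$ is $x+[-\frac12,\frac12]^d$.

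\begin{definition}[projection number]\label{def:M}
Let $K\ni\0$ be a finite connected subset of $\Z^d$, and let $\widehat K$ be the union of its cells. Set
\[
R=R(K):=R_0\vee\max\nolimits_{q\in\widehat K}|q|,\qquad w=w(K):=\ln^4R.
\]
An orthonormal frame of $\R^d$ gives coordinates $(u,v,z)\in\R\times\R\times\R^{d-2}$. Let $M(K)$ be the maximum, over all frames, of the number of cubes $w(j+[0,1]^{d-2})$, $j\in\Z^{d-2}$, that meet $z(\widehat K)$.
\end{definition}

Point the first $z$-axis at the farthest point of $\widehat K$. Since $\widehat K$ is connected, this shows that
\begin{equation}\label{eq:Mdiam}
M(K)\ge cR(K)/\ln^4R(K).
\end{equation}

For $V\subset\Z^d$, let $\langle\cdot\rangle_{V,L}$ denote the XY model that uses only the edges with both endpoints in $V$, with $\phi=0$ outside $B(L)$. This section proves the following result.

\begin{proposition}\label{prop:channels}
There exists $\beta_0(d)\ge5$ such that the following holds for $\beta\ge\beta_0$ and every $K$ as above. There are $k\ge2^{2-d}M(K)$ disjoint sets $V_1,\dots,V_k\subset\Z^d\setminus K$, vertices $y_i\in V_i$, and distinct vertices $x_i\in K$ with $x_i\sim y_i$, such that
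\[
\langle\cos2\phi_{y_i}\rangle_{V_i,L}\ge\tfrac12\qquad\text{for all $i$ and $L$.}
\]
Moreover, $m\ge\frac12$.
\end{proposition}

We first recall the path method of \cite{AMMSS,GS}. Let $\xi$ be an angle with density proportional to $e^{\beta\cos\xi}$, and put $\varrho:=E[e^{i\xi}]$. Then $\varrho\in(0,1)$, and $\varrho\to1$ as $\beta\to\infty$.

\begin{lemma}\label{lem:paths}
Let $\gamma$ be a random self-avoiding path in $V$ that starts at $y$ and stops on leaving $B(L)$. Let $\gamma'$ be an independent copy, and let $I$ be the number of edges they share. Then
\[
\langle\cos\phi_y\rangle_{V,L}^2\ge1/E[\varrho^{-2I}].
\]
\end{lemma}

\begin{proof}
Take independent uniform angles $\alpha_x$ for $x\in V\cap B(L)$, and set $\alpha=0$ elsewhere. On the edges, take independent copies $\xi_{xx'}=-\xi_{x'x}$ of $\xi$. Put $Y_{xx'}:=\alpha_x-\alpha_{x'}+\xi_{xx'}$. Given $Y$, the law of $\alpha$ is proportional to $\exp(\beta\sum\cos(\alpha_x-\alpha_{x'}-Y_{xx'}))$. Hence Lemma \ref{lem:mmp} gives
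\[
\big|E[e^{-i\alpha_y}\mid Y]\big|\le\langle\cos\phi_y\rangle_{V,L}.
\]
Averaging over $\gamma$ only, define the following function of $Y$:
\[
X:=E_\gamma\prod_{e\in\gamma}\frac{e^{iY_e}}\varrho=e^{i\alpha_y}E_\gamma\prod_{e\in\gamma}\frac{e^{i\xi_e}}\varrho.
\]
Then $1=E[Xe^{-i\alpha_y}]\le\langle\cos\phi_y\rangle_{V,L}\,(E|X|^2)^{1/2}$. In $E|X|^2$, an edge used by just one of $\gamma,\gamma'$ contributes the factor $1$. A shared edge contributes a factor of modulus at most $\varrho^{-2}$. So $E|X|^2\le E[\varrho^{-2I}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:channels}]
Fix a frame attaining $M(K)$. Among the cubes meeting $z(\widehat K)$, keep a largest class of indices $j$ modulo $2$. This leaves at least $2^{2-d}M(K)$ cubes, at mutual distance at least $w$. We construct one triple $(V,y,x)$ for each such cube $Q$.

\smallskip
\textbf{Step 1: a wedge avoiding $K$.} Let $p$ maximize $u$ among the points of $\widehat K$ with $z\in Q$. Put $a(u):=\max\{1,u/R\}$ and
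\[
W:=\{(u,v,z):\ u>u(p),\ z\in a(u)Q\}.
\]
On $\widehat K$ we have $u\le R$, and hence $a(u)=1$. So $W\cap\widehat K=\emptyset$ by the choice of $p$. Let $e_1$ be the first basis vector of $\R^{d-2}$, and choose $\sigma=\pm1$ such that $z(p)+\sigma[0,\frac w2]e_1\subset Q$.

\smallskip
\textbf{Step 2: a random curve in the wedge.} Let $U_{k,j}$ and $U'_{k,j}$, for $k\ge1$ and $j\ge2$, be independent and uniform on $[0,1]$. Set $\ell(r):=\frac w4a(u(p)+r)$. This function is non-decreasing and $\frac14$-Lipschitz. Let $f_k$ and $f_k'$ be the functions on $[0,\infty)$ that are linear between the nodes $j2^k$, vanish on $[0,2^k]$, and satisfy, for $j\ge2$,
\[
f_k(j2^k)=k^{-2}2^kU_{k,j},\qquad f'_k(j2^k)=k^{-2}2^kU'_{k,j}\,\mathbf 1_{2^k\le\ell((j-1)2^k)}.
\]
The sums $F:=\sum_kf_k$ and $F':=\sum_kf_k'$ are $2$-Lipschitz and vanish on $[0,2]$. If $f_k'(r)\ne0$, then $2^k\le\ell(r)$. Hence $0\le F'(r)\le2\ell(r)$. Define
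\[
\Gamma(r):=\big(u(p)+r,\ v(p)+F(r),\ a(u(p)+r)z(p)+\sigma F'(r)e_1\big).
\]
Then $\Gamma(0)=p$, and $\Gamma(r)\in W$ for $r>0$. Since $|z(p)|\le R$, the curve is $6$-Lipschitz. Its restriction to $[0,2]$ is deterministic.

\smallskip
\textbf{Step 3: passing to the lattice.} Let $V(\Gamma)$ be the set of vertices whose cells meet $\Gamma((0,\infty))$. This set is infinite and disjoint from $K$. It is connected, because the cells containing any given point form a connected subset of $\Z^d$.

Among the cells containing $p$, one belongs to $K$. Another meets $\Gamma((0,2])$, and so belongs to $V(\Gamma)$ for every realization. Join these two by a path of cells containing $p$. Let $x$ be the last vertex of this path in $K$, let $y$ be the next vertex, and let $\gamma_0$ be the part of the path from $y$ onward. Let $V$ be the union of $\gamma_0$ and of all possible sets $V(\Gamma)$. Let $\gamma$ be a self-avoiding path from $y$ to $B(L)^c$ inside $\gamma_0\cup V(\Gamma)$, chosen by a fixed rule.

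To check disjointness, consider the map $\Pi:=z/a(u)$. On $\Gamma$ it takes values in $Q$ and has modulus at most $2R$. Moving a point of $\Gamma$ by at most $\sqrt d$ therefore changes $\Pi$ by at most $3\sqrt d$. So $\Pi$ maps $V\cup\{x\}$ to within $3\sqrt d$ of $Q$. Since $w>6\sqrt d$, the sets $V\cup\{x\}$ for different cubes are disjoint.

\smallskip
\textbf{Step 4: intersections.} Let $\Gamma'$ be an independent copy of $\Gamma$. Call an integer $r\ge0$ a \textit{collision} if $|\Gamma(r)-\Gamma'(r)|\le20d$, and let $T$ be the number of collisions. Both curves are $6$-Lipschitz and parametrized by $u$. Hence every vertex of $V(\Gamma)\cap V(\Gamma')$ lies within bounded distance of $\Gamma(r)$ for some collision $r$. It follows that $I\le C(T+1)$.

Condition on $\Gamma'$. Let $\mathcal G_r$ be generated by the $U_{k,j}$ and $U'_{k,j}$ with $(j-1)2^k<r$. It determines $\Gamma$ on $[0,r]$. We bound the conditional probability of a collision at time $r+n$, where $n\ge8$.

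Take $k$ maximal with $2^k\le n/4$. One of the two nodes of $f_k$ next to $r+n$ has interpolation weight at least $\frac12$. This node satisfies $j\ge2$ and $(j-1)2^k\ge r+n-2^{k+1}\ge r$. So $U_{k,j}$ is independent of $\mathcal G_r$. Therefore $F(r+n)$ has conditional density at most $2k^22^{-k}\lesssim n^{-1}\ln^2n$.

For $F'$, put $b:=\min\{n,\ell(r+n)\}$. If $b\ge8$, take $k$ maximal with $2^k\le b/4$. The indicator at the corresponding node equals $1$, because
\[
\ell((j-1)2^k)\ge\ell(r+n)-2^{k-1}\ge2^k.
\]
So $F'(r+n)$ has conditional density at most $Cb^{-1}\ln^2b\lesssim b^{-3/4}$. The functions $F$ and $F'$ are independent. Also $\ell(r+n)\ge\frac w8\max\{1,n/R\}$, since $u(p)\ge-R$. For all $n\ge1$, including the trivial cases $n<8$ and $b<8$, we obtain
\[
P(r+n\text{ is a collision}\mid\mathcal G_r)\lesssim\frac{\ln^2(n+1)}n\Big(n^{-\frac34}+w^{-\frac34}\max\{1,n/R\}^{-\frac34}\Big).
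\]
The sum over $n$ is at most $C(1+w^{-3/4}\ln^3R)=2C$.

Thus, given $\mathcal G_r$, the expected number of collisions at times $\ge r$ is at most a constant $C_1(d)$. Summing over ordered tuples of collisions gives $E[T^n]\le n!\,C_1^n$ for all $n$. So $I$ has an exponential moment that is bounded uniformly in $K$, $Q$ and $L$. Hence $E[\varrho^{-2I}]\le\frac43$ once $\beta\ge\beta_0(d)$. Lemma \ref{lem:paths} now gives
\[
\langle\cos2\phi_y\rangle_{V,L}\ge2\langle\cos\phi_y\rangle_{V,L}^2-1\ge\tfrac12.
\]
Finally, apply Lemma \ref{lem:paths} to the same path with $V=\Z^d$ and let $L\to\infty$. This gives $m^2\ge\frac34$, and $m\ge0$ by Lemma \ref{lem:mmp}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

From now on $\beta\ge\beta_0(d)$. The dimension $d\ge3$ is arbitrary until the last paragraph of this section.

\subsection{The cost of rotating the boundary}

\begin{proposition}\label{prop:twist}
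Let $K\subset B(L)$ be connected and contain $\0$. For $h\in[0,\pi/2]$,
\begin{equation}\label{eq:up}
\P_{L,h}(\C=K)\le e^{-ch^2M(K)}\,\P_L(\C=K).
\end{equation}
If $K\subset B(L-1)$, then also
\begin{equation}\label{eq:down}
\P_{L,h}(\C=K)\ge e^{-Ch^2|K|}\,\P_L(\C=K).
\end{equation}
\end{proposition}

\begin{proof}
For $x\in K$, write $s_x=|s_x|\cos\alpha_x$ with $\alpha_x\in\{0,\pi\}$. On $\{\C=K\}$, every edge leaving $K$ is closed. In \eqref{eq:weight}, fix $(t_x)_{x\in K}$ and the states of the edges inside $K$, and sum over everything else. Up to a factor independent of $h$, the result is
\[
Z(h):=\sum_{\alpha\in\{0,\pi\}^K}\int e^{H}\prod_{y\in B(L)\setminus K}d\phi_y,
\]
where $\phi=h$ outside $B(L)$ and
\begin{equation}\label{eq:H}
\begin{split}
H={}&\beta\sum_{xy\subset K}|s_x||s_y|\cos(\alpha_x-\alpha_y)+\beta\sum_{xy\cap K=\emptyset}\cos(\phi_x-\phi_y)\\
&+\beta\sum_{x\in K,\,y\notin K,\,x\sim y}\big(|s_x|\cos(\phi_y-\alpha_x)-|t_x||\sin\phi_y|\big).
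\end{split}
\end{equation}
The partition function of the full XY model does not depend on $h$, by rotation invariance. Therefore
\begin{equation}\label{eq:RN}
\P_{L,h}(\C=K)=\E_L\big[Z(h)/Z(0);\ \C=K\big].
\end{equation}

We now use the expansion
\[
-|\sin\phi|=-\frac2\pi+\frac4\pi\sum_{n\ge1}\frac{\cos2n\phi}{4n^2-1}.
\]
It shows that, up to an additive constant, $H$ has the form considered in Lemma \ref{lem:mmp}, with phases that are multiples of $h$. So lowering couplings can only increase $Z(h)/Z(0)$.

Take $(V_i,y_i,x_i)_{i\le k}$ from Proposition \ref{prop:channels}. Keep the couplings on the edges inside each $V_i$. For each $i$ with $|t_{x_i}|\ge\frac12$, also keep the term $\cos2\phi_{y_i}$ with coefficient $1$. This is allowed, since its original coefficient is at least $\frac{2\beta}{3\pi}\ge1$. Delete all other couplings. The system then factorizes. Rotating each $V_i$ by $h$ gives
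\begin{equation}\label{eq:product}
\frac{Z(h)}{Z(0)}\le\prod_{i:\,|t_{x_i}|\ge1/2}\frac{\langle e^{\cos2(\phi_{y_i}+h)}\rangle_{V_i,L}}{\langle e^{\cos2\phi_{y_i}}\rangle_{V_i,L}}.
\end{equation}

Write $e^{\cos2\phi}=\sum_{n\ge0}b_n\cos2n\phi$. The Taylor series of the exponential shows that $b_n\ge0$ and $b_1\ge1$. Under $\langle\cdot\rangle_{V_i,L}$, we have $\langle\sin2n\phi_{y_i}\rangle=0$ by symmetry, and $\langle\cos2n\phi_{y_i}\rangle\ge0$ by Lemma \ref{lem:mmp}. So in each factor of \eqref{eq:product}, the denominator exceeds the numerator by
\[
\sum\nolimits_nb_n(1-\cos2nh)\langle\cos2n\phi_{y_i}\rangle\ge\tfrac12(1-\cos2h)=\sin^2h.
\]
The denominator is at most $e$, so each factor is at most $1-e^{-1}\sin^2h$. By Lemma \ref{lem:basic}(2), on $\{\C=K\}$ we get
\[
\E_L[Z(h)/Z(0)\mid\omega]\le(1-c_1e^{-1}\sin^2h)^k.
\]
Together with \eqref{eq:RN}, this proves \eqref{eq:up}.

For \eqref{eq:down}, substitute $\phi_y\to\phi_y+h$ for all $y\notin K$ in $Z(h)$. The boundary value becomes $0$, and only the last sum in \eqref{eq:H} changes. Write its terms as $g_{xy}(\phi_y)$, and let $\langle\cdot\rangle$ be the measure with partition function $Z(0)$. Both $g_{xy}$ and this measure are invariant under $\phi\to-\phi$. Jensen's inequality gives
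\[
\ln\frac{Z(h)}{Z(0)}\ge\frac12\sum_{x,y}\big\langle g_{xy}(\phi_y+h)+g_{xy}(\phi_y-h)-2g_{xy}(\phi_y)\big\rangle.
\]
Given all other variables, $\phi_y$ has a bounded density. The second derivative of $g_{xy}$ is a measure of bounded total variation. So each of the at most $2d|K|$ terms is $O(h^2)$, and \eqref{eq:down} follows from \eqref{eq:RN}.
\end{proof}

\subsection{The percolation probability}

For finite connected $K\ni\0$, set $r_h(K):=\P_h(\C=K)/\P(\C=K)$. Letting $L\to\infty$ in Proposition \ref{prop:twist} gives
\begin{equation}\label{eq:r}
e^{-Ch^2|K|}\le r_h(K)\le e^{-ch^2M(K)}.
\end{equation}

\begin{proposition}\label{prop:M}
We have $\P(|\C|=\infty)=0$. Moreover, for $k\ge1$ and $h\in(0,\pi/2]$,
\begin{gather}
\P(M(\C)\ge k)\le Ck^{-\frac12},\label{eq:Mtail}\\
\E[1-r_h(\C)]=\P_h(|\C|=\infty)\asymp h.\label{eq:theta}
\end{gather}
\end{proposition}

\begin{proof}
By rotation invariance and Lemma \ref{lem:basic}(1),
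\[
\sin h\cdot\E_L[s_{\0}]=\E_{L,h}[t_{\0}]=\E_{L,h}\big[|t_{\0}|;\ \C\not\subset B(L)\big].
\]
Using Lemma \ref{lem:basic}(2) for the upper bound, we get
\begin{equation}\label{eq:finiteL}
\sin h\cdot\E_L[s_{\0}]\le\P_{L,h}(\C\not\subset B(L))\le2c_1^{-1}\sin h.
\end{equation}
Under $\P_L$ we always have $\C\subset B(L)$. So summing \eqref{eq:up} over $K$ yields
\[
\E_L\big[1-e^{-ch^2M(\C)}\big]\le Ch.
\]
Taking $h=k^{-1/2}$ gives \eqref{eq:Mtail} under $\P_L$, uniformly in $L$. By \eqref{eq:Mdiam}, the laws of $\C$ under $\P_L$ are tight. Hence $\C$ is finite under $\P$, and \eqref{eq:Mtail} passes to the limit.

By \eqref{eq:up} and the same tightness, $\P_{L,h}(\C\subset B(L))$ converges to $\P_h(|\C|<\infty)=\E[r_h(\C)]$. Now \eqref{eq:theta} follows from \eqref{eq:finiteL} and $m\ge\frac12$.
\end{proof}

In particular, Lemma \ref{lem:basic}(1) applies to all clusters under $\P$. Thus
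\begin{equation}\label{eq:two}
\E[t_xt_y]=\E[|t_xt_y|;\,x\leftrightarrow y]\asymp\P(x\leftrightarrow y),
\end{equation}
where the last step uses Lemma \ref{lem:basic}(2).

\subsection{The one-arm probability}

By \eqref{eq:Mdiam} and \eqref{eq:Mtail},
\begin{equation}\label{eq:armup}
\theta_d(N)\le\P\big(M(\C)\ge cN/\ln^4N\big)\lesssim N^{-\frac12}\ln^2N.
\end{equation}

For the lower bound, let $B:=B(AN)$, where $A$ is a large integer. Let $X_D:=\sum_{x\in D\cap B}|t_x|$ for each cluster $D$. The covariances in \eqref{eq:two} are non-negative. Cover the pairs $x,y\in B$ with $|x-y|_\infty\le2N$ by $O(A^d)$ boxes of radius $3N$. By Lemma \ref{lem:sums}, these pairs contribute at most $CA^dN^{d+2}$ to $\E[S_B^2]$, whereas $\E[S_B^2]\ge c(AN)^{d+2}$. Fix $A$ so that the remaining pairs contribute at least $N^{d+2}$. Let $\sum'$ denote the sum over clusters of $\ell^\infty$-diameter greater than $2N$. Then \eqref{eq:two} gives
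\[
\E\sum\nolimits'X_D^2\ge N^{d+2}.
\]
Every vertex $x$ of such a cluster is connected to the complement of $B_x(N)$. So $\E\sum'X_D\le|B|\theta_d(N)$. By the independence of the signs, Jensen's inequality and Lemma \ref{lem:sums},
\[
\E\sum\nolimits'X_D^3\le\E\Big(\sum\nolimits_DX_D^2\Big)^{3/2}\le\E|S_B|^3\lesssim N^{\frac32(d+2)}.
\]
The Cauchy--Schwarz inequality $(\E\sum'X_D^2)^2\le\E\sum'X_D\cdot\E\sum'X_D^3$ now yields
\begin{equation}\label{eq:armlow}
\theta_d(N)\ge cN^{-\frac d2+1}.
\end{equation}

Now take $d=3$. Then \eqref{eq:armup} and \eqref{eq:armlow} give \eqref{eq:main}. Next,
\[
\theta_3^h(N)=\E\big[r_h(\C);\ \C\not\subset B(N-1)\big].
\]
The first bound in \eqref{eq:off} follows from \eqref{eq:r} and \eqref{eq:Mdiam}. By \eqref{eq:theta}, we also have $\theta_3^h(N)\ge\theta_3(N)-Ch$. With \eqref{eq:armlow}, this gives the second bound. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

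The first two claims of Item (1) are in Proposition \ref{prop:M}. For the third, \eqref{eq:two} and translation invariance give
\[
\E[S_{B(N)}^2]\lesssim N^d\,\E|\C\cap B(2N)|,\qquad N^d\,\E|\C\cap B(N)|\lesssim\E[S_{B(2N)}^2].
\]
So $\E|\C\cap B(N)|\asymp N^2$ by Lemma \ref{lem:sums}.

\subsection{Upper bound on the volume}

The next lemma contains the last claim of Item (3).

\begin{lemma}\label{lem:local}
For $N\ge1$ and $\lambda>0$, the probability that some cluster has at least $\lambda N^{\frac d2+1}$ vertices in $B=B_x(N)$ is at most $Ce^{-c\lambda^2}$.
\end{lemma}

\begin{proof}
On this event, choose such a cluster $D$ as a function of $\omega$. By Lemma \ref{lem:basic}(2), with conditional probability at least $c$ we have
\[
X_D:=\sum\nolimits_{y\in D\cap B}|t_y|\ge c\lambda N^{\frac d2+1}.
\]
For at least one of the two signs of $D$, we have $|S_B|\ge X_D$. Now apply Lemma \ref{lem:basic}(1) and Lemma \ref{lem:sums}.
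\end{proof}

We next use the energy argument behind Marstrand's projection theorem (see \cite{Mat}).

\begin{lemma}\label{lem:proj}
For $K$ as in Definition \ref{def:M} and any non-empty $K'\subset K$,
\[
M(K)\ge c\,w(K)^{2-d}\,\frac{|K'|^2}{\sum_{x,y\in K'}(1+|x-y|)^{2-d}}.
\]
\end{lemma}

\begin{proof}
Choose the frame uniformly at random, and assign each $x\in K'$ to a cube containing $z(x)$. Two points can be assigned to the same cube only if $|z(x-y)|\le w\sqrt d$. This has probability at most $Cw^{d-2}(1+|x-y|)^{2-d}$. So for some frame, the number of ordered pairs sharing a cube is at most $Cw^{d-2}\sum_{x,y}(1+|x-y|)^{2-d}$. By the Cauchy--Schwarz inequality, the number of occupied cubes is at least $|K'|^2$ divided by this number of pairs.
\end{proof}

For $n\ge2$, let $\mathsf E_n$ be the event that some cluster has at least $r^{\frac d2+1}\ln n$ vertices in $B_x(r)$, for some $x\in B(n)$ and some dyadic $r\le4n$. By Lemma \ref{lem:local},
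\[
\P(\mathsf E_n)\le Ce^{-c\ln^2n}.
\]
On $\{|\C|\ge n\}\setminus\mathsf E_n$, choose a connected set $K'\subset\C$ with $\0\in K'$ and $|K'|=n$. For every $x\in K'$,
\[
\sum_{y\in K'}(1+|x-y|)^{2-d}\lesssim\sum_{r\le4n\text{ dyadic}}r^{2-d}\min\{n,r^{\frac d2+1}\ln n\}\lesssim n^{1-\frac2\delta}\ln^2n.
\]
To see the last step for $d<6$, split the sum at $r=n^{2/(d+2)}$ and note that $1-\frac2\delta=\frac{6-d}{d+2}$. For $d\ge6$, every term is at most $\ln n$ and $\delta=2$.

If $R(\C)\le n^2$, we apply Lemma \ref{lem:proj}, in which $w\lesssim\ln^4n$. Otherwise we apply \eqref{eq:Mdiam}. In both cases,
\begin{equation}\label{eq:Mvol}
M(\C)\ge cn^{\frac2\delta}\ln^{6-4d}n\qquad\text{on }\{|\C|\ge n\}\setminus\mathsf E_n.
\end{equation}
Combining this with \eqref{eq:Mtail} gives
\begin{equation}\label{eq:volup}
\P(|\C|\ge n)\lesssim n^{-\frac1\delta}\ln^{2d-3}n,\qquad\E[|\C|\wedge n]\lesssim n^{1-\frac1\delta}\ln^{2d-3}n.
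\end{equation}

\subsection{Lower bound in low dimensions}

Let $3\le d\le6$, so that $1-\frac1\delta=\frac4{d+2}$. Put
\[
Y:=|\C\cap B(N)|,\qquad n:=N^{\frac d2+1}\ln^{-A}N,\qquad k:=N^{\frac d2+1}\ln N.
\]
We know that $\E Y\ge cN^2$. By Lemma \ref{lem:local}, $\E[Y;Y>k]=o(1)$. By \eqref{eq:volup}, $\E[Y;Y<n]=o(N^2)$ if $A$ is large enough. Hence for large $N$,
\[
\P(Y\ge n)\ge cN^2/k=cN^{-\frac d2+1}\ln^{-1}N.
\]
The matching upper bound follows from \eqref{eq:volup}, which completes Item (3). Since $|\C|\ge Y$, we also get $\P(|\C|\ge n)\ge n^{-1/\delta}\ln^{-C}n$ for all large $n$.

\subsection{Lower bound in high dimensions}

Let $d>6$, so that $\delta=2$. By \eqref{eq:theta} and the lower bound in \eqref{eq:r}, we have $ch\le\E[1\wedge Ch^2|\C|]$. Taking $h=k^{-1/2}$ gives $\E[|\C|\wedge k]\ge c\sqrt k$. For $n\le k$, \eqref{eq:volup} then yields
\[
c\sqrt k\le C\sqrt n\,\ln^{2d-3}n+k\,\P(|\C|\ge n).
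\]
With $k=n\ln^{4d}n$, this gives $\P(|\C|\ge n)\ge cn^{-1/2}\ln^{-2d}n$ for large $n$. The first claim of Item (2) is now proved in all dimensions.

\subsection{The mean cluster size}

We have
\[
\chi(h):=\E_h\big[|\C|;\,|\C|<\infty\big]=\sum\nolimits_{n\ge1}\E\big[r_h(\C);\ |\C|\ge n\big].
\]
By \eqref{eq:r} and \eqref{eq:Mvol}, the term with index $n\ge2$ is at most
\[
\P(|\C|\ge n)\exp\big(-ch^2n^{\frac2\delta}\ln^{6-4d}n\big)+\P(\mathsf E_n).
\]
Let $A'$ be a large constant. The terms with $n>h^{-\delta}\ln^{A'}(1/h)$ have a bounded sum. By \eqref{eq:volup}, the other terms sum to at most $h^{1-\delta}\ln^C(1/h)$.

Conversely, \eqref{eq:theta} gives $\chi(h)\ge n\big(\P(|\C|\ge n)-Ch\big)$ for every $n$. Take $n=\lfloor h^{-\delta}\ln^{-A'}(1/h)\rfloor$ with $A'$ large. The lower bound on the volume tail shows that the bracket is at least $h$ when $h$ is small. So $\chi(h)\ge h^{1-\delta}\ln^{-C}(1/h)$. This completes the proof of Theorem \ref{thm2}. \qed

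\end{document}
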